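\documentclass[11pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\makeatletter
\renewcommand{\paragraph}{\@startsection{paragraph}{4}{\z@}%
{2ex \@plus 1ex \@minus .2ex}{-1em}{\normalfont\normalsize\bfseries}}
\makeatother

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\no}{\mathcal{N}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\dist}{dist}

\title[Minimal stretch factors of punctured surfaces]{Minimal stretch factors of punctured surfaces in every genus and for every number of punctures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a universal additive constant, the least normalized entropy of a pseudo-Anosov homeomorphism of a non-orientable surface of genus $g\geq3$ with $n$ punctures. It is $W(n/g)$ for even $g$ and $\frac32W(n/g)$ for odd $g$, where $W$ is the Lambert function. We also solve the corresponding problem for orientable surfaces, which answers questions of Yazdi and of Kin--Takasawa.
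\end{abstract}

\maketitle

\section{Introduction}

Let $S_{g,n}$ and $\no_{g,n}$ denote the orientable and the non-orientable surface of genus $g$ with $n$ punctures. A pseudo-Anosov homeomorphism $f$ of such a surface expands one measured foliation and contracts another by a factor $\lambda(f)>1$, its stretch factor. Write $\ell'_{g,n}$ for the least value of $\log\lambda(f)$ on $\no_{g,n}$, and $\ell_{g,n}$ for the least value among orientation-preserving maps of $S_{g,n}$.

Khan--Partin--Winarski \cite{KPW} proved that $\ell'_{g,n}\asymp 1/g$ when $n$ is fixed, with constants that depend on $n$. We find the dependence on both variables, including the leading coefficient as $n/g\to\infty$. Let $W:[0,\infty)\to[0,\infty)$ be the inverse of $w\mapsto we^w$, so that $W(t)=\log t-\log\log t+o(1)$ as $t\to\infty$.

\begin{thm}\label{thm:main}
There is a constant $C$ such that for all $g\geq3$ and $n\geq0$ for which $\no_{g,n}$ has a pseudo-Anosov homeomorphism,
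\[
\bigl|(g+n)\,\ell'_{g,n}-\kappa_g\,W(n/g)\bigr|\leq C,
\qquad\text{where}\quad
\kappa_g=\begin{cases}1&\text{if $g$ is even,}\\ 3/2&\text{if $g$ is odd.}\end{cases}
\]
\end{thm}

The existence hypothesis is needed because $\no_{3,0}$ has no such homeomorphism \cite[Proposition 8.8]{Strenner}. Our constructions show that it holds with at most finitely many exceptions. For orientable surfaces, a divisibility condition takes the place of parity.

\begin{thm}\label{thm:or}
Let $d_{g,n}$ be the largest divisor of $g-1$ that is coprime to $n$. There is a constant $C$ such that for all $g\geq2$ and $n\geq0$,
\[
\bigl|(g+n)\,\ell_{g,n}-\min\{W(n/d_{g,n}),\,2W(n/g)\}\bigr|\leq C.
\]
\end{thm}

\paragraph{Explicit bounds}
Penner \cite{Penner} proved that
\begin{equation}\label{eq:penner}
\ell_{g,n}\geq\frac{\log2}{12g-12+4n}
\end{equation}
and that $\ell_{g,0}\asymp1/g$. Since $\ell'_{g,n}\geq\ell_{g-1,2n}$ and $1+W(t)\asymp\log(2+t)$, our theorems and \eqref{eq:penner} give the following.

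\begin{cor}\label{cor}
In the ranges above, and with constants independent of $g$ and $n$,
\[
\ell'_{g,n}\asymp\frac{\log(2+n/g)}{g+n}\qquad\text{and}\qquad\ell_{g,n}\asymp\frac{\log(2+n/g)}{g+n}.
\]
For fixed $g$ we have $\displaystyle\lim_{n\to\infty}\frac{n\,\ell'_{g,n}}{\log n}=\kappa_g$ and $\displaystyle\lim_{n\to\infty}\frac{n\,\ell_{g,n}}{\log n}=1$.
\end{cor}

We do not determine the bounded terms in Theorems \ref{thm:main} and \ref{thm:or}. In particular, we do not settle McMullen's question \cite{McMullen} of whether $g\,\ell_{g,0}$ converges.

\paragraph{Asymptotic behavior of punctured surfaces}
Tsai \cite{Tsai} showed that $\ell_{g,n}\asymp(\log n)/n$ for fixed $g\geq2$. The order $1/g$ was obtained by Valdivia \cite{Valdivia} along rational rays, and by Yazdi \cite{YazdiUpper} both for fixed $n$ and uniformly for $g\geq Cn\log^2n$. Yazdi \cite{YazdiLower} also proved that $\ell_{g,n}\geq C_\alpha g^{-2-\alpha}\log|\chi|/|\chi|$ for each $\alpha>0$. He conjectured that $g^{-2-\alpha}$ can be replaced by $g^{-1}$, and asked for the behavior of $\ell_{g,n}$ in the whole $(g,n)$-plane. Kin--Takasawa \cite{KT} asked whether $n\,\ell_{g,n}/\log n$ has a limit and what its value is. They showed that the upper limit is at most $2$ for infinitely many $g$. Corollary \ref{cor} proves Yazdi's conjecture and answers both questions.

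\paragraph{Non-orientable surfaces}
Besides \cite{KPW}, there are sharp results for restricted classes of maps. Liechti--Strenner treat maps with an orientable invariant foliation in small genus \cite{LS}, and maps from Penner's construction \cite{LSPenner}, where the parity of the genus also plays a role.

\paragraph{Techniques}
As in \cite{Tsai,YazdiLower}, the lower bound begins by using Lefschetz numbers to find a periodic point of small period. We then show that the flat metric has a large embedded neighborhood of this point, bounded by hyperbolas that carry many singular or marked points. Counting these points gives the leading term. When the count is nearly as small as possible, it determines the topology of the surface, and this is where parity and divisibility enter.

The upper bound uses fibered faces, as in \cite{McMullen,YazdiUpper,KPW}. For large $n/g$ we let the fibration approach the boundary of a face, an idea of Kin--Takasawa \cite{KT}. Our manifolds are different from theirs, and we estimate stretch factors from an action of the fundamental group by similarities.

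\paragraph{Outline}
Section \ref{sec:lower} contains the lower bounds. Section \ref{sec:tools} collects what we need about fibered $3$-manifolds. In Section \ref{sec:proof} we construct the examples and prove both theorems.

\section{Periodic points and lower bounds}\label{sec:lower}

Throughout the paper, $C$ denotes a positive universal constant whose value may change from line to line. Let $\Sigma$ be a closed surface with $G=-\chi(\Sigma)\geq1$, so $G=g-2$ or $G=2g-2$. We regard the punctures as a set $\Lambda\subset\Sigma$ of $n$ marked points. Let $f$ be a pseudo-Anosov homeomorphism of $(\Sigma,\Lambda)$, orientation-preserving if $\Sigma$ is orientable. Let $\lambda$ be its stretch factor and put $h=\log\lambda$.

\paragraph{Weights and quadrants}
Give $\Sigma$ the singular flat metric in which $f$ stretches the horizontal direction by $\lambda$ and the vertical direction by $\lambda^{-1}$. A point $z$ with $p(z)$ horizontal prongs has cone angle $p(z)\pi$, and its separatrices bound $2p(z)$ \emph{quadrants}. The \emph{weight} of $z$ is $\omega(z)=p(z)-2+\mathbf 1_\Lambda(z)$. Weights are non-negative, and the Euler--Poincar\'e formula gives
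\begin{equation}\label{eq:weight}
\sum_{z\in\Sigma}\omega(z)=n+2G.
\end{equation}

For a periodic point $z$, let $m(z)$ be the least $m\geq1$ such that $f^m$ fixes $z$ and its quadrants. Each quadrant at $z$ has an orbit of size $m(z)$. Put $M=84G$ and let $X$ be the finite set of points with $m(z)\leq M$. Let $Q$ be the number of $f$-orbits of quadrants at points of $X$. An orbit in $X$ contributes at least two to $Q$ if its points have at least two prongs. It contributes an even number if its return map preserves the local orientation.

The goal of this section is the following proposition, whose hypothesis we assume until the end of the section.

\begin{prop}\label{prop:lower}
Suppose that $Gh\leq10^{-4}$, and put $\mathcal L=\log\frac1{Gh}$.
\begin{enumerate}[(i)]
\item Some point of $X$ has at least two prongs, so $Q\geq2$. Moreover $(n+2G)h\geq\frac12\min\{Q,4\}\,\mathcal L-C$.
\item If $G$ is odd, then $(n+2G)h\geq\frac32\mathcal L-C$.
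\item If $\Sigma$ is orientable, then $(n+2G)h\geq\min\{2\mathcal L,\log\frac1{dh}\}-C$ for some divisor $d$ of $g-1$ coprime to $n$.
\end{enumerate}
\end{prop}

\subsection{Points of small period}
If $\Sigma$ is non-orientable, let $\wt f:\wt\Sigma\to\wt\Sigma$ be the orientation-preserving lift of $f$ to the orientation double cover. Otherwise let $\wt f=f$.

\begin{lem}\label{lem:short}
The eigenvalues of $\wt f$ on $H_*(\wt\Sigma)$ are roots of unity of order at most $M$, and
\[
\sum_{x\in X}(p(x)-1)\geq G.
\]
\end{lem}
\begin{proof}
Forget the marked points and consider the Nielsen--Thurston normal form of $\wt f$. Its entropy is at most $h$ \cite[Expos\'e 10]{FLP}. If a piece $R$ of period $k$ were pseudo-Anosov, then \eqref{eq:penner} would give $kh\geq\log2/(6|\chi(R)|)$. As $k|\chi(R)|\leq2G$, this contradicts $Gh\leq10^{-4}$. So all pieces are periodic. An orientable hyperbolic $2$-orbifold has $|\chi|\geq1/42$, so the map has order at most $84G$ on each orbit of pieces. There are at most $6G$ oriented reducing curves. The first claim now follows from the Mayer--Vietoris sequence.

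The cyclotomic polynomial of order $l$ is a product of integer powers of the polynomials $t^k-1$ with $k\mid l$. Hence the Lefschetz numbers have the form $L(\wt f^j)=\sum_{k\mid j}a_k$, where $a_k=0$ for $k>M$ and $\sum_ka_k=\chi(\wt\Sigma)$. A fixed point of $\wt f^j$ with $p$ prongs has index $1-p$ if its prongs are fixed, and index $1$ otherwise. By M\"obius inversion, $a_k$ is the number of points of period $k$ minus the sum of $p(z)$ over the points $z\in\wt\Sigma$ with $m(z)=k$. Summing over $k\leq M$ gives
\[
\chi(\wt\Sigma)\geq\sum_{z\in\wt\Sigma,\ m(z)\leq M}(1-p(z)).
\]
The points in this sum project into $X$, and the second claim follows.
\end{proof}

\subsection{An embedded neighborhood of $X$}
Let $Z$ be the union of $X$, $\Lambda$ and the set of singularities. No leaf segment joins two points of $Z$, since a power of $f$ would preserve it and change its length. Put $\delta=\lambda^M-1$, so that $\delta\leq168Gh<1/8$.

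\paragraph{Tips}
A quadrant $A$ at $x\in X$ has horizontal and vertical coordinates $(s,t)$, in which $f^{m(x)}$ acts by $(s,t)\mapsto(\lambda^{m(x)}s,\lambda^{-m(x)}t)$. Let $c_A$ be the supremum of the numbers $c$ for which the coordinate chart extends to a locally isometric map
\[
\{(s,t)\neq(0,0):s,t\geq0,\ st<c\}\longrightarrow\Sigma\setminus Z.
\]
Write $U_A$ for this region when $c=c_A$. The region $\{st\leq c\}$, without the origin, is compact modulo $f^{m(x)}$. It follows that $c_A>0$. Also $c_A<\infty$, because every point of $\Sigma$ is within bounded distance of $Z$. By the same compactness, the continuous extension of the chart sends some point of the hyperbola $st=c_A$ into $Z$. We call such a point a \emph{tip}. The set of tips is invariant under $f^{m(x)}$, so every interval $(t_0,\lambda^Mt_0]$ contains the $t$-coordinate of a tip, and likewise for $s$. The number $c_A$ depends only on the orbit of $A$.

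\begin{lem}\label{lem:cross}
Suppose that a horizontal separatrix $H$ and a vertical separatrix $V$, both starting in $X$, cross at distances $a$ and $b$ from their origins. Then $c_A\leq2\delta ab$ for each quadrant $A$ bordering $H$ or $V$.
\end{lem}
\begin{proof}
Let $A'$ border $V$ on the side from which $H$ arrives, and let $A$ border $H$ on the side into which $V$ continues. Near the crossing, the point $(s,t)$ of $A$ is the point $(a-s,b+t)$ of $A'$. We have $c_{A'}\leq ab$, since otherwise $(a,b)\in U_{A'}$ would map to the origin of $H$.

Choose a tip of $A'$ at height $b+t$ with $0<t\leq\delta b$. Its horizontal coordinate is less than $a$. If $c_A>at$, then $U_A$ contains the rectangle $(0,a]\times[0,t]$. The top side of this rectangle follows the horizontal leaf from $V$ to the chosen tip, and so meets $Z$. This is impossible, so $c_A\leq\delta ab$.

Next choose a tip $(a-s,t)$ of $A$ with $0<s\leq(1-\lambda^{-M})a$. Then $t\leq\delta\lambda^Mb$. If $c_{A'}>s(b+t)$, then $U_{A'}$ contains $[0,s]\times[b,b+t]$, one side of which follows the vertical leaf from $H$ to this tip. Again this is impossible, so
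\[
c_{A'}\leq(1-\lambda^{-M})(1+\delta\lambda^M)ab\leq2\delta ab.
\]
Exchanging the horizontal and vertical directions gives the bound for the other two quadrants.
\end{proof}

\begin{lem}\label{lem:overlap}
Suppose that two distinct interior points $(s,t)\in U_A$ and $(s',t')\in U_{A'}$ have the same image. Then a separatrix bordering $A$ crosses a separatrix bordering $A'$, at horizontal distance $a\leq s+s'$ and vertical distance $b\leq t+t'$. The same holds in any covering space of $\Sigma$.
\end{lem}
\begin{proof}
Place the two regions in the plane so that their charts agree near the common point $z$. Let $x$ and $x'$ be their origins.

Suppose first that $x$ and $x'$ lie on the same side of the horizontal line through $z$, with $t\leq t'$. Move vertically from $z$ to the horizontal axis of $U_A$. If $t=t'$, we are on both horizontal separatrices. They must then coincide, and so do the two given points. If $t<t'$, the horizontal separatrix of $A$ runs inside $U_{A'}$ to the vertical axis of $U_{A'}$, which is the required crossing. The case where $x$ and $x'$ lie on the same side of the vertical line is symmetric.

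Otherwise $z$ lies inside the rectangle with opposite corners $x$ and $x'$. The sets $\{st\geq c_A\}$ and $\{s't'\geq c_{A'}\}$ are convex, so each misses a closed half-plane with $z$ on its boundary. These two half-planes share a ray from $z$. Follow it to the boundary of the rectangle; the charts agree along the way. The exit point is not $x$ or $x'$, because both charts avoid $Z$. So it lies on an axis of one region and inside the other region. That axis continues inside the other region to a corner of the rectangle, which is the required crossing.
\end{proof}

Let $K=(8\delta)^{-1/2}$ and $R_A=U_A\cap(0,K\sqrt{c_A})^2$. The regions $R_A$ are embedded in $\Sigma$ and pairwise disjoint. Indeed, an overlap of $R_A$ and $R_{A'}$ with $c_{A'}\leq c_A$ would give $c_A<2\delta(2K\sqrt{c_A})^2=c_A$ by the two lemmas.

\paragraph{Spokes}
In each orbit of quadrants choose one straight segment from the origin to a tip. We call its images under the powers of $f$ \emph{spokes}. For a spoke $e$ with tip $(s,t)$ in $A$, put $\sigma(e)=s/\sqrt{c_A}$. Then $\sigma(fe)=\lambda\sigma(e)$. So each orbit contains $T$ consecutive spokes with $K^{-1}<\sigma<K$, where
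\begin{equation}\label{eq:T}
Th\geq\log\frac1{8\delta}-h\geq\mathcal L-C.
\end{equation}
We give these spokes the \emph{indices} $0,\dots,T-1$. Their interiors lie in the regions $R_A$, and are therefore disjoint.

\begin{proof}[Proof of Proposition \ref{prop:lower}(i)]
The first assertion follows from Lemma \ref{lem:short}. At a tip, the tangent line to the hyperbola bounds a small closed half-disk that lies in $U_A$, apart from its center. Suppose that $k\geq1$ indexed spokes end at $v\in Z$. Their half-disks give $k$ disjoint closed sectors of angle $\pi$ at $v$, so $p(v)\geq k+1$. Also $v\notin X$, since the regions $R_A$ at a point of $X$ are dense near that point. Hence
\begin{equation}\label{eq:k}
\omega(v)\geq\max\{1,k-1\}\geq k/2.
\end{equation}
By \eqref{eq:weight} we get $n+2G\geq QT/2$, and \eqref{eq:T} completes the proof.
\end{proof}

\subsection{Two orbits of quadrants}
In proving (ii) we may assume that $Q=2$, by (i). The same is true for (iii), where $Q$ is even. Then $X$ is a single orbit of points with $p\geq2$ prongs, and $m=m(x)=p|X|$. Lemma \ref{lem:short} becomes
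\begin{equation}\label{eq:G}
G\leq m-|X|.
\end{equation}

\begin{lem}
The return map $f^{|X|}$ rotates the prongs at each point of $X$ with order $p$.
\end{lem}
\begin{proof}
The return map acts on the quadrants with order $p$, so the only alternative is that $p=2$ and it acts as a reflection. In that case $\Sigma$ is non-orientable. Let $\psi$ be the orientation-reversing lift of $f^{|X|}$ to $\wt\Sigma$. Its fixed points lie over the fixed points of $f^{|X|}$ at which the local orientation is reversed. These have $m(z)\leq2|X|\leq M$, so they are exactly the points of $X$. All the fixed points of $\psi$ have the same index $\pm1$, and so $L(\psi)\neq0$.

On the other hand, $\psi^2$ is a power of $\wt f$, so the eigenvalues of $\psi$ on $H_1$ have modulus one. Since $\psi$ reverses the intersection form, they are permuted by $\zeta\mapsto-1/\zeta=-\overline\zeta$. Their sum is therefore zero, and $L(\psi)=1-0-1=0$, a contradiction.
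\end{proof}

We can now label the separatrices at $X$ by $i\in\ZZ/m$, as $H_i$ (horizontal) and $V_i$ (vertical), so that $f$ adds one to each label. The quadrants come in two \emph{types}: $A_i$ lies between $V_i$ and $H_i$, and $A_i'$ lies between $V_i$ and $H_{i+r}$, for a fixed $r$. Going around a point of $X$ shows that $|X|=\gcd(m,r)$. The \emph{front} of a spoke is the side facing the horizontal separatrix of its quadrant, and the other side is its \emph{back}. Thus $f^me$ lies in front of $e$.

\paragraph{Bridges}
Put $D=9m$, and note that $Dh\leq C$. A \emph{bridge} is the union of two spokes of index less than $T-D$ with a common endpoint whose period exceeds $D$. We call this endpoint its \emph{midpoint}. A bridge is \emph{mixed} if its spokes have different types, and \emph{pure} otherwise. For a bridge $\alpha$ we write $\alpha_i=f^i\alpha$. The arcs $\alpha_0,\dots,\alpha_D$ have disjoint interiors. In a graph with vertex set $X$, a \emph{gap} is the angle between two consecutive ends of edges, and a \emph{face} is a component of the complement.

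\begin{lem}\label{lem:bigon}
For each bridge $\alpha$, the arcs $\alpha_0$ and $\alpha_m$ bound an open disk $B(\alpha)$ that lies in front of both spokes of $\alpha$. It is disjoint from $X$ and from all indexed spokes.
\end{lem}
\begin{proof}
Consider the graph with edges $\alpha_0,\dots,\alpha_D$. It has $2(D+1)$ gaps. All but $2m$ of them are \emph{standard}, meaning that they lie between $f^ie$ and $f^{i+m}e$ for a spoke $e$ of $\alpha$ and some $0\leq i\leq D-m$. (If $\alpha$ is pure, this uses that the indices of its spokes differ by more than $D$.)

The Euler characteristics of the faces sum to $-G-|X|+D+1$, so by \eqref{eq:G} at least $D+1-m$ faces are disks. If each of them had a non-standard gap or at least three gaps, then $D+1-m\leq2m+\frac23(D+1)$, which is false. So some disk has at most two gaps, all standard. A standard gap is flanked by two distinct edges $\alpha_i$ and $\alpha_{i+m}$. The disk is therefore a bigon between these edges, lying in front of both spokes of $\alpha_i$. Apply $f^{-i}$ to obtain $B(\alpha)$. An indexed spoke that met $B(\alpha)$ would have to start in one of its two gaps, and no spoke does.
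\end{proof}

In particular, the fronts of the two spokes of a bridge form one side of the bridge.

\begin{lem}\label{lem:mixed}
Let $\alpha$ be a mixed bridge, let $\Gamma$ be the graph with edges $\alpha_0,\dots,\alpha_{m-1}$, and let $d$ be the number of components of $\Gamma$. A regular neighborhood of each component has one boundary circle in front and one behind. Every face is an annulus joining a front circle to a back circle. Moreover $2d$ divides $G$.
\end{lem}
\begin{proof}
Choose the labels so that $\alpha_i$ runs from $A_i$ to $A'_{i+\nu}$. Each gap of $\Gamma$ contains one separatrix. The back of $\alpha_i$ joins the gaps containing $V_i$ and $V_{i+\nu}$, and the front joins those containing $H_i$ and $H_{i+\nu+r}$. So the boundary of a neighborhood of $\Gamma$ consists of $\gcd(m,\nu)$ back circles and $\gcd(m,\nu+r)$ front circles.

Pushing $\alpha_m$ across $B(\alpha)$ to $\alpha_0$ isotopes $f$, relative to $X$, to a map $f_0$ that preserves $\Gamma$ and permutes its edges cyclically. This map is transitive on front circles and on back circles. Hence either every face has circles of both kinds, or none does. In the second case the union $F$ of the faces with front circles satisfies $f(F)=F\setminus\overline{B(\alpha)}$. That is impossible, because $f$ preserves area.

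Every face thus has at least two boundary circles. The Euler characteristics of the faces sum to $m-|X|-G\geq0$. So all faces are annuli, $G=m-\gcd(m,r)$, and $\gcd(m,\nu)=\gcd(m,\nu+r)$. This common value equals $\gcd(m,\nu,r)$, which is the number $d$ of components. If $m/d$ is even, then $\nu/d$ and $(\nu+r)/d$ are odd, so $r/d$ is even. Whatever the parity of $m/d$, it follows that $G/d=m/d-\gcd(m/d,r/d)$ is even.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}(ii)]
Since $G$ is odd, Lemma \ref{lem:mixed} shows that there is no mixed bridge. Consider the spokes of index less than $T-2D$. Suppose that for one of the two types, no two of these spokes form a bridge. At an endpoint of period greater than $D$, \eqref{eq:k} gives weight at least $1$ per spoke of that type and $1/2$ per spoke of the other type. There are at most $2D$ other endpoints, and at each of them we lose at most $1$. Hence $n+2G\geq\frac32(T-2D)-2D$, and \eqref{eq:T} gives the result.

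It remains to exclude the case where these spokes form a pure bridge of each type. The images of the two bridges under $f^i$, $0\leq i<m$, are bridges with distinct midpoints, since there is no mixed bridge. They form a graph with $2m$ edges. By \eqref{eq:G}, the Euler characteristics of its faces sum to $2m-|X|-G\geq m$.

Each quadrant contains two ends of edges, one in front of the other. There is a number $\nu$ such that an edge joins the rear end in $A_i$ to the forward end in $A_{i+\nu}$ for every $i$. Define $\nu'$ in the same way for the other type. Starting from the gap containing $V_i$, follow the back of an edge to the gap between the two ends in $A_{i+\nu}$. Then follow the front of the next edge to the gap containing $H_{i+2\nu}$. Continuing along two edges of the other type leads to the gap containing $V_{i+2\nu-r-2\nu'}$. So the faces have $\gcd(m,2\nu-2\nu'-r)$ boundary circles in total.

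There must be at least $m$ circles. Hence there are exactly $m$, all faces are disks, and $r\equiv2(\nu-\nu')\pmod m$. Therefore $G=m-\gcd(m,2(\nu-\nu'))$, which is even. This is a contradiction.
\end{proof}

\subsection{Orientable surfaces}
This subsection is needed only for Theorem \ref{thm:or}.

\begin{proof}[Proof of Proposition \ref{prop:lower}(iii)]
Orient the spokes away from $X$. Those of one type have their fronts on the left, and those of the other type on the right. By Lemma \ref{lem:bigon}, every bridge is mixed.

For a bridge $\alpha$ with midpoint $v$, let $\beta(\alpha)\geq1$ be the total weight of $B(\alpha)\cup\{v\}$. These sets are disjoint for distinct bridges. If every bridge has $\beta\geq2$, then counting as above gives $n+2G\geq2(T-2D)-2D$, and we are done. So let $\beta(\alpha)=1$. Then $p(v)=3$, the disk $B=B(\alpha)$ has weight zero, and $v$ has period $q\leq n+2G$. By \eqref{eq:weight} and the next observation we will be able to locate the marked points. The sides of $B$ are transverse to the horizontal foliation. Its corners at $X$ contain no prong, and its corners at $v$ and $f^mv$ together contain $p(v)$ prongs. The Euler--Poincar\'e formula then gives $\sum_{z\in B\cup\{v\}}(p(z)-2)=0$. Hence $B\cup\{v\}$ contains exactly $\beta(\alpha)=1$ marked point.

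Let $\Gamma$, $d$, $\nu$ and $f_0$ be as in Lemma \ref{lem:mixed} and its proof, so $d$ divides $g-1$. Let $c$ be the larger of the two constants $c_A$. We will show that $\gcd(d,n)=1$ and $\lambda^q\geq1/(Cdh)$, which proves the proposition.

\smallskip
\emph{The cyclic cover.} The components and faces of $\Gamma$ form a cyclic chain. Unwrap it to an infinite cyclic cover $\wh\Sigma$. Number the lifted components $\Gamma_l$, $l\in\ZZ$, from back to front, and say that the vertices of $\Gamma_l$ have \emph{level} $l$. The generating deck transformation raises levels by $d$. A lift $\wh f$ of $f$ raises levels by some $j$.

Let $S\subset\Sigma$ be finite and $f$-invariant, and let $\Omega_l$ be the open side in front of $\Gamma_l$. Let $\Phi(S)$ be the number of lifts of points of $S$ in $\Omega_l\setminus\wh f\Omega_l$ minus the number in $\wh f\Omega_l\setminus\Omega_l$. This does not depend on $l$, since $\wh f$ permutes the lifts. We have $\wh f\Omega_l=\Omega_{l+j}$, except that for one residue class of $l$ modulo $d$ a lift of $B\cup\operatorname{int}\alpha_m$ must be removed. Summing over $d$ consecutive values of $l$ gives
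\[
d\,\Phi(S)=j|S|+|S\cap(B\cup\operatorname{int}\alpha_m)|.
\]
Taking $S=\Lambda$, we get $d\mid jn+1$, so $\gcd(d,n)=1$. Taking $S$ to be the orbit of $v$, we get $d\,\Phi(S)=jq+1$. For a single orbit, $\Phi(S)$ is the power of the deck transformation that takes a lift $\wh v$ of $v$ to $\wh f^q\wh v$. So the lift $\theta$ of $f^q$ that fixes $\wh v$ lowers levels by exactly one.

\smallskip
\emph{A crossing between different levels.} Let $e$ and $e'$ be the lifts of the spokes of $\alpha$ that end at $\wh v$. Choose $i$ with $\sigma(\theta^ie)\leq\sigma(e')<\sigma(\theta^{i+1}e)$. The cone angle at $\wh v$ is $3\pi$, so the closed half-disks of two of these three spokes meet arbitrarily close to $\wh v$. These two spokes start at different levels: otherwise they would be $e$ and $e'$, whose half-disks are disjoint. Their values of $\sigma$ differ by a factor of at most $\lambda^q$. By Lemma \ref{lem:overlap}, a horizontal separatrix $H$ and a vertical separatrix $V$ from different levels cross at distances $a$ and $b$ with
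\begin{equation}\label{eq:ab}
ab\leq5c\lambda^q.
\end{equation}

\smallskip
\emph{Twisting.} We may assume that $f_0^m$ is the identity near $\Gamma$. On each complementary annulus it is then the same power $\tau$ of a Dehn twist. We claim that $\tau\neq0$. Direct the edges from type $A$ to type $A'$, so that the two boundary circles of each annulus are directed in parallel. The map $f_0^\nu$ advances each back circle by one edge. If $\tau=0$, it must also advance each front circle by one edge, which is what $f_0^{\nu+r}$ does. Then $r\equiv0\pmod m$ and $|X|=m$, contrary to $p\geq2$.

Let $\psi$ be the lift of $f^d$ that preserves levels, and put $k=m/d$. Then $\psi^k$ preserves $H$ and $V$. Consider the loop $\zeta=H[a,\lambda^ma]\cup V[\lambda^{-m}b,b]$, where the brackets indicate distance from the origin. It is the difference between the path $H[0,a]\cup V[0,b]$ and its image under $\psi^k$. This path joins different levels and $\tau\neq0$, so $\zeta$ is homologous to a non-zero multiple of the core of an annulus. Hence $\zeta$ separates the two ends of $\wh\Sigma$.

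If $\psi^i\zeta$ is disjoint from $\zeta$, it therefore lies in front of $\zeta$ or behind it. For $0<i<k$, the loops $\psi^i\zeta$ and $\psi^{k-i}\zeta$ cannot both be disjoint from $\zeta$. If they were on the same side, $\psi^k\zeta$ would be disjoint from $\zeta$, whereas these loops share a point. If they were on opposite sides, $\psi^{i(k-i)}\zeta$ would be on both sides. When $\psi^i\zeta$ meets $\zeta$, one of $\psi^{i}H$ and $\psi^{-i}H$ crosses $V[\lambda^{-m}b,b]$ within distance $\lambda^{2m}a\leq2a$ of its origin. So, counting $H$ itself, at least $k/4$ distinct separatrices cross this segment within distance $2a$ of their origins.

\smallskip
\emph{Packing.} Each of these separatrices borders a quadrant with constant $c$. At each crossing take the open vertical segment of length $c/(8a)$ on the side of that quadrant. These segments lie in $V$. They are disjoint, since Lemmas \ref{lem:overlap} and \ref{lem:cross} would otherwise give $c\leq2\delta\cdot4a\cdot c/(4a)<c$. At most two of them extend beyond $V[\lambda^{-m}b,b]$, so
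\[
\Bigl(\frac k4-2\Bigr)\frac{c}{8a}\leq mhb.
\]
For $k\geq16$ this gives $c\leq64\,dh\,ab$. For $k<16$ we have $G\leq m<16d$, and Lemma \ref{lem:cross} gives $c\leq C\,dh\,ab$. Together with \eqref{eq:ab}, this shows that $\lambda^q\geq1/(Cdh)$.
\end{proof}

\section{Fibered 3-manifolds and stretch factors}\label{sec:tools}

In this section we recall the theory of fibered faces, give a criterion for hyperbolicity, and describe our method for bounding stretch factors. We call a compact $3$-manifold $Y$ \emph{hyperbolic} if its interior, or that of its orientation double cover, has a complete hyperbolic metric of finite volume.

\subsection{Fibered faces}
The following theorem is due to Thurston \cite{ThurstonNorm,ThurstonBull} and Fried \cite{Fried}; see also \cite{McMullen}. The non-orientable case follows by pulling back to the orientation double cover, as in \cite{KPW}.

\begin{thm}\label{thm:cone}
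Let $Y$ be hyperbolic. The classes of closed $1$-forms that are non-singular on $Y$ and on $\partial Y$ form an open cone $\mathcal K\subset H^1(Y;\RR)$. A primitive integral class $u\in\mathcal K$ defines a fibration with connected fiber $F_u$ and pseudo-Anosov monodromy. On each component of $\mathcal K$, the function $-\chi(F_u)$ extends to an integral linear function. The logarithm of the stretch factor extends to a continuous function that is homogeneous of degree $-1$.
\end{thm}

On a boundary torus with basis $\mu,\gamma$, the fiber has $\gcd(u(\mu),u(\gamma))$ boundary circles. If $Y$ is non-orientable and $u$ is odd on some orientation-preserving loop, then $F_u$ is non-orientable. This is because $w_1(Y)$ is then neither $0$ nor $u\bmod2$, and so does not vanish on $\ker u$.

Filling in the punctures on one boundary torus amounts to Dehn filling along the slope killed by $u$. By Thurston's Dehn filling theorem \cite{ThurstonBull}, the result is hyperbolic if the slopes used avoid a finite set. When the result is hyperbolic, the new monodromy is pseudo-Anosov. Its stretch factor is no larger than before, since pseudo-Anosov maps minimize entropy.

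\subsection{Drilling curves from fibers}
The next lemma is a version of a standard criterion; compare \cite{LM,HKK}. Let $P$ be a compact orientable surface with $\chi(P)<0$. Let $Y$ be obtained from an orientable $P$-bundle over the circle by drilling out finitely many essential, non-peripheral simple closed curves in distinct fibers. Their lifts to $P\times\RR$, ordered by height, give a sequence $(c_k)_{k\in\ZZ}$ of curves in $P$. Two curves \emph{cross} if their geometric intersection number is positive.

\begin{lem}\label{lem:hyp}
Suppose that every essential non-peripheral curve in $P$ crosses some $c_k$. Suppose also that whenever $c_j$ and $c_k$ are isotopic and $j<k$, some $c_l$ with $j<l<k$ crosses them. Then $Y$ is hyperbolic.
\end{lem}
\begin{proof}
The manifold $Y$ is irreducible and the undrilled fibers are incompressible. It is not Seifert fibered, since such a fiber would be horizontal and yet misses a boundary torus. By Thurston's hyperbolization theorem \cite{ThurstonBull}, it suffices to show that every incompressible torus $\mathcal T$ is boundary parallel.

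Cut $Y$ along fibers into blocks, each equal to $P\times I$ with one curve removed, and make $\mathcal T$ meet these fibers minimally. The fundamental group of a block is $\pi_1(P)*_\ZZ\ZZ^2$, amalgamated along a maximal cyclic subgroup of $\pi_1(P)$. Each of its $\ZZ^2$ subgroups is conjugate into the second factor. So $\mathcal T$ is boundary parallel if it lies in one block.

Otherwise $\mathcal T$ is cut into annuli. Along a component of its preimage in $P\times\RR$, all these annuli have cores homotopic to one curve $\gamma\subset P$. If an annulus joins the two ends of the $k$th block, it is isotopic in $P\times I$ to a vertical one, so $\gamma$ does not cross $c_k$. If it returns to the same end, it cuts off a solid torus from $P\times I$. By minimality this solid torus contains $c_k$, so $\gamma$ is isotopic to $c_k$.

If the component is compact, its lowest and highest annuli give $c_j\simeq\gamma\simeq c_k$ with $j<k$, and no curve in between crosses $\gamma$. This is excluded. So the component passes through every block, and $\gamma$ is peripheral. Each annulus is then parallel to $\partial P\times I$ within its block, and $\mathcal T$ is boundary parallel.
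\end{proof}

\subsection{An action by similarities}
Let $u$ define a fibration of $Y$ whose monodromy is pseudo-Anosov with stretch factor $\lambda=e^h$. The transverse measure of an invariant foliation gives a pseudo-metric on the universal cover of the fiber. Its completed metric quotient is the usual dual tree. For a suitable choice between the two foliations, each $\gamma\in\pi_1(Y)$ acts on this space and multiplies distances by $\lambda^{u(\gamma)}$. No subgroup of finite index has a fixed point, because non-peripheral loops in the fiber have positive translation length.

Given a base point $o$, write $\|\gamma\|=\dist(o,\gamma o)$. Then
\begin{equation}\label{eq:word}
\|\gamma\gamma'\|\leq\|\gamma\|+\lambda^{u(\gamma)}\|\gamma'\|,\qquad\|\gamma^{-1}\|=\lambda^{-u(\gamma)}\|\gamma\|.
\end{equation}

\begin{lem}\label{lem:fix}
If $u(\gamma)>0$, then $\gamma$ has a unique fixed point $o_\gamma$. For every $\mu$ commuting with $\gamma$,
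\[
\dist(o,o_\gamma)\leq\frac{\|\gamma\|}{u(\gamma)h}\qquad\text{and}\qquad\|\mu\|\leq(1+\lambda^{u(\mu)})\frac{\|\gamma\|}{u(\gamma)h}.
\]
\end{lem}
\begin{proof}
The map $\gamma^{-1}$ is a contraction, so $o_\gamma$ exists and is unique. The first inequality follows from
\[
\lambda^{u(\gamma)}\dist(o,o_\gamma)=\dist(\gamma o,o_\gamma)\leq\|\gamma\|+\dist(o,o_\gamma).
\]
The second follows because $\mu$ fixes $o_\gamma$.
\end{proof}

\section{Minimal stretch factors for punctured surfaces}\label{sec:proof}

We now prove Theorems \ref{thm:main} and \ref{thm:or}. Put $w=W(n/G)$, so that $G/n=e^{-w}/w$ when $n>0$, and define
\[
\Theta=\begin{cases}
w&\text{if $\Sigma$ is non-orientable and $G$ is even,}\\
\frac32w&\text{if $\Sigma$ is non-orientable and $G$ is odd,}\\
\min\{W(n/d_{g,n}),2w\}&\text{if $\Sigma$ is orientable.}
\end{cases}
\]
In all cases $w\leq\Theta\leq2w$, and $|w-W(n/g)|\leq\log3$. Both theorems therefore say that the least value of $(g+n)h$ is $\Theta+O(1)$. We may ignore finitely many pairs $(g,n)$.

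The lower bound follows from Section \ref{sec:lower}. We may assume that $w\geq10$ and $nh\leq\Theta$. Then $Gh\leq2e^{-w}\leq10^{-4}$ and $\mathcal L\geq w-\log2$. In the orientable case we also have $\log\frac1{dh}\geq W(n/d_{g,n})$ for all $d\leq d_{g,n}$. Proposition \ref{prop:lower} gives $nh\geq\Theta-C$.

We prove the upper bound in five steps. Step 1 treats the case where $n/G$ is small. In Steps 2 and 3 we construct the fibrations used for all other values of $n/G$. Step 4 bounds their stretch factors, and Step 5 assembles the estimates.

\subsection*{Step 1: Few punctures}

\begin{lem}\label{lem:few}
There is $\epsilon>0$ with the following property. If $\max\{n,1\}\leq\epsilon G$, then $\Sigma$ with $n$ punctures has a pseudo-Anosov homeomorphism with $h\leq C/G$.
\end{lem}
\begin{proof}
Let $\Sigma_*$ be $S_{2,0}$ if $\Sigma$ is orientable and $\no_{3,0}$ otherwise. Put $G_*=-\chi(\Sigma_*)\in\{2,1\}$. Choose curves $a,b$ meeting once in a one-holed torus in $\Sigma_*$, and integral cohomology classes $\xi_a,\xi_b$ dual to them. If $\Sigma_*=\no_{3,0}$, fix a lift of $b$ to the double cover $S_{2,0}$ and also call it $b$. Choose two filling loops $\gamma_1,\gamma_2$ in $S_{2,0}$ that are homologous to $b$ but not freely homotopic. For example, take $[\gamma^j,\gamma'^j]b$ for two suitable large values of $j$, where $\gamma$ fills and $\gamma'$ does not commute with $\gamma$. Let $L_1,L_2\subset\Sigma_*\times S^1$ be the graphs of the corresponding loops $S^1\to\Sigma_*$, in general position, and let $Y$ be their exterior.

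The manifold $Y$, or its orientation double cover, is the mapping torus of a pure braid on $S_{2,0}$. The strands of this braid follow filling loops, no two of which are freely homotopic. (The two lifts of $b$ are not homologous.) Suppose that a power of the braid preserves an essential curve. By Kra's theorem \cite{Kra}, pushing one point around a filling loop is pseudo-Anosov, so this curve must bound a disk in $S_{2,0}$. The disk contains two marked points, and their loops then have freely homotopic powers. This is impossible, since roots in a surface group are unique. So the braid is pseudo-Anosov and $Y$ is hyperbolic.

Let $\mu_j,\ell_j$ be a meridian and a longitude of $L_j$. The graphs of $\gamma_1$ and $\gamma_2$ are homologous in $S_{2,0}\times S^1$, so there is $\eta\in H^1(Y;\ZZ)$ with $\eta(\mu_j)=\pm1$ for $j=1,2$. In the non-orientable case $\eta$ is the transfer of such a class from the double cover. Let $\xi_0$ be the class of the projection to $S^1$, and let $e$ be the linear function of Theorem \ref{thm:cone} on the cone containing $\xi_0$. For $u$ in this cone and in the span of $\xi_0,\xi_a,\xi_b$, we have $e(u)=G_*u(S^1)+u(L_1)+u(L_2)$. Thus
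\[
e(\xi_0)=G_*+2,\qquad e(\xi_a)=0,\qquad e(\xi_0-\xi_b)=G_*.
\]
In the orientable case $e(\eta)$ is even, because for large $i$ the fiber of $i\xi_0+\eta$ has two boundary circles.

Put $q=\max\{n,1\}$ and $i=\lfloor G/((G_*+2)q)\rfloor$. Fix a copy of $a$ in a fiber of $\xi_0$, and consider
\[
u=iq\,\xi_0+q\,\eta+k(\xi_0-\xi_b)+l\,\xi_a.
\]
Choose the integers $k$ and $l$ so that $e(u)=G+2q$ and $u(a)=1$. This is possible, and $|k|,|l|\leq Cq$. The class $u$ is primitive. If $\epsilon$ is small, then $u/(iq)$ lies in a fixed compact neighborhood of $\xi_0$ in $\mathcal K$, so $h\leq C/G$. The fiber is non-orientable when $Y$ is, since $u(a)$ is odd.

We have $u(\mu_j)=\pm q$ and $u(\ell_j)=q(i+\eta(\ell_j))$. So the fiber has $q$ boundary circles on each torus, and capping them all gives $\Sigma$. The boundary slopes leave every finite set as $i\to\infty$. For small $\epsilon$ we may therefore fill one torus if $n\geq1$, and both if $n=0$.
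\end{proof}

\subsection*{Step 2: Fibrations for even $G$}
For $\varepsilon=\pm1$, take $(\RR/\ZZ)^2\times[0,1]$ with the identification $(x,y,1)\sim(\varepsilon x,-y,0)$. Let $Y_\varepsilon$ be the exterior of the three curves
\[
L=\{x=y=0\},\qquad c_1=\{y=\tfrac12,\ z=\tfrac13\},\qquad c_2=\{x=\tfrac12,\ z=\tfrac23\}.
\]
It is orientable exactly when $\varepsilon=-1$. Lemma \ref{lem:hyp}, applied to $Y_{-1}$ or to the double cover of $Y_1$, shows that it is hyperbolic.

Choose a circle-valued function $\theta_1(y,z)$ off $c_1$ that equals $-y$ near $z=0$ and $y$ for $z\geq0.4$, and vanishes on $y=0$. Choose $\theta_2(x,z)$ off $c_2$ that equals $x$ for $z\leq0.6$ and $\varepsilon x$ near $z=1$, and vanishes on $x=0$. These functions wind $\pm2$ times around $c_1$ and $\pm(1-\varepsilon)$ times around $c_2$, respectively. For $m_1,m_2,N>0$, consider the closed form
\[
u=m_1\,d\theta_2+m_2\,d\theta_1+N\,dz.
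\]
It is positive on $\partial_x$ for $z\leq\frac12$, on $\partial_y$ for $z\geq\frac12$, and along $L$. Hence $u\in\mathcal K$.

Suppose that $m_1,m_2,N$ are integers with no common factor. Before $L$ is removed, the part of the fiber with $z\leq\frac12$ is an $m_1$-fold cover of a one-holed annulus, and the part with $z\geq\frac12$ is an $m_2$-fold cover of one. The fiber has $N$ boundary circles on $L$. On $c_1$ and $c_2$ it has
\[
b_1=\gcd(m_1,2m_2)\qquad\text{and}\qquad b_2=\gcd(m_2,(1-\varepsilon)m_1)
\]
boundary circles. So it has $N+b_1+b_2$ punctures, and the capped surface has $-\chi=m_1+m_2-b_1-b_2$. For even $G$ we use three choices.
\begin{enumerate}[(A)]
\item Take $\varepsilon=1$ and $m_1=G+1$. Let $m_2$ be the largest power of $2$ with $m_2\leq n/(4+w)$, and let $N=n-1-m_2$. Then $b_1=1$ and $b_2=m_2$. The fiber is $\no_{g,n}$, since $u(c_1)=m_1$ is odd.
\item Take $\varepsilon=-1$, $m_1=\frac G2+1$, $m_2=\frac G2+2$ and $N=n-3$. Then $b_1+b_2=3$, and the fiber is $S_{g,n}$.
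\item Take $\varepsilon=-1$, $m_1=G+d$, $m_2=d$ and $N=n-d$, where $d=d_{g,n}$. The class is primitive because $\gcd(d,n)=1$. Since $m_1/d$ is odd, $b_1=b_2=d$. Filling the punctures on $c_2$ gives $S_{g,n}$.
\end{enumerate}
In (C) the filling identifies the meridian of $c_2$ with the $\pm J$th power of $c_2$, where $J=2m_1/d$. This changes the monodromy of the punctured torus bundle by the $\pm J$th power of the twist about $c_2$. Consecutive lifts of $c_1$ now cross, so the filled manifold is hyperbolic by Lemma \ref{lem:hyp}.

\subsection*{Step 3: Fibrations for odd $G$}
Let $P$ be the Klein bottle $\RR\times(\RR/\ZZ)$ modulo $(x,y)\sim(x+1,-y)$. In $P\times\RR$ consider the three lines
\[
L=\{x=0,\ 3y-z/2\in\ZZ\}
\]
and the M\"obius bands $E_k=\{|y-k/2|\leq\frac1{20},\ z=k\}$ for $k\in\ZZ$. Each $E_k$ meets $L$ once. Put $c_k=\partial E_k$. Let $Y_0$ be the quotient of the exterior of $L\cup\bigcup_kc_k$ by the map $(x,y,z)\mapsto(x,y+\frac12,z+1)$.

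\begin{lem}\label{lem:klein}
The manifold $Y_0$ is hyperbolic. After $L$ is made vertical, the curves $c_0$ and $c_1$ project to disjoint curves in the thrice-punctured Klein bottle.
\end{lem}
\begin{proof}
Let $\rho:\RR\to[0,1]$ be a bump function supported in $|x|<\frac14$ with $\rho(0)=1$. The shear $(x,y,z)\mapsto(x,y-z\rho(x)/6,z)$, for $|x|\leq\frac12$, makes $L$ vertical, with punctures at $x=0$, $y\in\frac13\ZZ$. It fixes $c_0$ and moves $c_1$ by at most $\frac16$, so their projections are disjoint. The monodromy $\phi$ takes each projected $c_k$ to $c_{k+1}$. Its sixth power is the square of a Dehn twist about the curve $\gamma=\{x=\frac12\}$.

Pass to the orientation double cover, a torus with six punctures, and put the two lifts of each $c_k$ at slightly different heights. These two lifts are not isotopic, since there are punctures on both sides of $c_k$. Nor is a lift of $c_j$ isotopic to a lift of $c_k$ for $j\neq k$. Otherwise a power of $\phi$ would preserve $c_j$, although $c_j$ crosses $\gamma$.

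A curve that crosses no lift of any $c_k$ crosses no lift of $\gamma$, because the curves $c_{6k}$ twist more and more about $\gamma$. The lifts of $c_0$, $c_1$ and $\gamma$ cut the torus into eight rectangles, each containing at most one puncture. Such a curve is therefore trivial or peripheral, and Lemma \ref{lem:hyp} applies.
\end{proof}

Let $\theta$ be a circle-valued function on $Y_0$, independent of $x$, that is constant away from $E_0$ and increases by one as we cross $E_0$ upward. Consider
\[
u=j\,dx+N\,dz+r\,d\theta.
\]
If $j>0$, this form is positive on $\partial_x$. If also $N>C|r|$, it is positive along $L$, and then $u\in\mathcal K$. Take $j=(G+1)/2$, $r=\pm1$ and $N$ an integer. Then $u(c_0)=2j$, and $u=\pm1$ on the meridian of $c_0$. So $u$ is primitive. The fiber has one boundary circle on $c_0$ and $3N+r$ on $L$.

Before $L$ is removed, the flow in the $x$-direction is a Seifert fibration over a flat orbifold minus a disk, and a generic orbit meets the fiber $2j$ times. So the fiber then has $\chi=-2j$. The capped surface has $-\chi=2j-1=G$, and it is non-orientable because $G$ is odd. This gives our last family.
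\begin{enumerate}[(D)]
\item If $n\not\equiv1\pmod3$, choose $N$ and $r=\pm1$ with $3N+r+1=n$. The fiber is $\no_{g,n}$. If $n\equiv1\pmod3$, choose $r=1$ and $3N+1=n$. The fiber is $\no_{g,n+1}$, and in Step 5 we fill the puncture on $c_0$.
\end{enumerate}

\subsection*{Step 4: Bounding the stretch factor}
Put $\mm=m_1+m_2$ in cases (A)--(C), and $\mm=2j$ in case (D). Write $a\preceq b$ if $a\leq C\lambda^{C\mm}b$, and let $\kappa(m)=\max\{1,1/(mh)\}$.

\begin{lem}\label{lem:stretch}
The stretch factor $\lambda=e^h$ of the monodromy satisfies
\[
\lambda^N\preceq\kappa(m_1)\kappa(m_2)\ \text{ in (A) and (B)},\qquad
\lambda^N\preceq J\kappa(m_1)\ \text{ in (C)},\qquad
\lambda^{2N}\preceq\kappa(2j)\ \text{ in (D)}.
\]
\end{lem}
\begin{proof}
In the cyclic cover defined by $z$, let $V$ be the slab $0\leq z\leq1$ in cases (A)--(C), and the slab $-\frac12\leq z\leq\frac32$ in case (D). It is the product of a surface and an interval, with two curves removed. Let $H$ be the fundamental group of its bottom surface. Then $\pi_1(V)$ is generated by $H$ and two meridians $\mu_1,\mu_2$. Each $\mu_i$ commutes with an element $\gamma_i$ representing the $i$th curve, oriented so that $u(\gamma_i)>0$. We have $\gamma_1\in H$ and $\gamma_2\in\langle H,\mu_1\rangle$. In case (D), Lemma \ref{lem:klein} lets us take $\gamma_2\in H$.

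A path from the bottom of $V$ to the top gives an element $t$ with $tHt^{-1}\subset\pi_1(V)$. We fix these elements, and a finite generating set of $H$, independently of $u$. On any fixed element of $\pi_1(V)$ we have $|u|\leq C\mm$. Moreover $u(t)\geq N-C\mm$ in cases (A)--(C), and $u(t)\geq2N-C\mm$ in case (D).

We use the action by similarities, in case (C) through the fundamental group of the filled manifold. Take the base point $o=t^{-1}o_{\gamma_1}$, and let $\Delta$ be the largest value of $\|\gamma\|$ on the generators of $H$. By \eqref{eq:word} and Lemma \ref{lem:fix},
\[
\|t\|\preceq\kappa(u(\gamma_1))\Delta,\qquad
\|\mu_1\|\preceq\kappa(u(\gamma_1))\Delta,\qquad
\|\mu_2\|\preceq\kappa(u(\gamma_2))\|\gamma_2\|.
\]
In case (C) we use instead $\|\mu_2\|\preceq J\|\gamma_2\|$, which follows from $\mu_2=\gamma_2^{\pm J}$ and $Ju(\gamma_2)=2m_1$. Also $\|\gamma_2\|\preceq\kappa(m_1)\Delta$ in cases (A)--(C), and $\|\gamma_2\|\preceq\Delta$ in case (D).

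Let $\Xi$ be the right-hand side of the inequality to be proved. We have shown that $\|t\|$, $\|\mu_1\|$ and $\|\mu_2\|$ are all $\preceq\Xi\Delta$. In particular $\Delta>0$, since $H$, $\mu_1$, $\mu_2$ and $t$ generate a subgroup of index at most two. For a generator $\gamma$ of $H$ with $\|\gamma\|=\Delta$,
\[
\lambda^{u(t)}\Delta=\dist\bigl(to,(t\gamma t^{-1})\,to\bigr)\leq\|t\|+\|t\gamma t^{-1}\|+\lambda^{u(\gamma)}\|t\|\preceq\Xi\Delta.
\]
Dividing by $\Delta$ proves the lemma.
\end{proof}

\subsection*{Step 5: Covering all pairs $(g,n)$}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:or}]
It remains to find a pseudo-Anosov homeomorphism with $(g+n)h\leq\Theta+C$. Lemma \ref{lem:few} does this for $n\leq\epsilon G$.

Suppose next that $n\geq K_0G$, where $K_0$ is a large universal constant. For non-orientable surfaces use (A) or (D), according to the parity of $G$. For orientable surfaces use (B) if $\Theta=2w$, and (C) otherwise. In every case $\mm\leq Cn/w$. We claim that $nh\leq\Theta+C$. We may assume that $nh\geq\Theta\geq w$, and then $\kappa(G)\leq e^w$. The bound $\Xi$ of Lemma \ref{lem:stretch} is estimated as follows.
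\begin{itemize}
\item In (A), $\kappa(m_2)\leq C$ by the choice of $m_2$, so $\Xi\leq Ce^w$.
\item In (B), $\Xi\leq Ce^{2w}$.
\item In (C), $\Theta=W(n/d)$. Thus $1/(dh)\leq e^\Theta$ and $G/d=\Theta e^\Theta/(we^w)\leq2e^\Theta$. Hence $\Xi=2\max\{m_1/d,1/(dh)\}\leq Ce^\Theta$.
\item In (D), $\Xi\leq e^w$, while $2N\geq\frac23n-C$.
\end{itemize}
In (A)--(C) we have $N\geq n-C\mm$. Taking logarithms in Lemma \ref{lem:stretch} therefore gives
\[
(1-C/w)\,nh\leq\Theta+C
\]
in all four cases. As $\Theta\leq2w$ and $w$ is large, the claim follows. It also implies that $Gh\leq Ce^{-w}$, so $(g+n)h\leq\Theta+C$.

In case (D) with $n\equiv1\pmod3$, we must still fill the puncture on $c_0$. This puncture is fixed, and the monodromy preserves the local orientation there, since the corresponding boundary component of $Y_0$ is a torus. If it had one prong, it would lie in $X$ and contribute two orbits of quadrants. Proposition \ref{prop:lower}(i) would give $Q\geq4$, and hence $nh\geq2w-C$. For large $K_0$ this contradicts $nh\leq\frac32w+C$. So the puncture has at least two prongs, and the map remains pseudo-Anosov, with the same stretch factor, when the puncture is filled.

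Finally suppose that $\epsilon G\leq n\leq K_0G$. We may assume that $G$ is large. Use (A), (B) or (D), according to the type of $\Sigma$. The classes $u/G$ lie in a fixed compact subset of $\mathcal K$, so $h\leq C/G$ by Theorem \ref{thm:cone}. In case (D), the boundary slope on $c_0$ leaves every finite set as $G\to\infty$, so we may fill that puncture when necessary. Thus $(g+n)h\leq C$ in this range, which completes the proof.
\end{proof}

\end{document}
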